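# Endpoint variation and jump inequalities for Fourier partial sums

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $r$-variation Carleson operator is of weak type $(r',r')$ for every $2<r<\infty$. This endpoint was left open by the theorem of Oberlin, Seeger, Tao, Thiele and Wright. We also prove the jump inequality for Fourier partial sums on every $L^p$, $1<p<\infty$, with the optimal exponent $\max(2,p')$. As an application, we determine exactly which gauges $\Phi$ give finite $\Phi$-variation almost everywhere for the partial sums of every $L^2$ function. The upper bounds all come from one pointwise estimate for the modulus of variation of the partial sums.

## 1. Introduction

Write $e(t)=e^{2\pi it}$ and $p'=p/(p-1)$. On $\mathbb R$ and on $\mathbb T=\mathbb R/\mathbb Z$, respectively, put
$$S_\xi f(x)=\int_{-\infty}^{\xi}\hat f(\eta)e(\eta x)\,d\eta,\qquad S_Nf(x)=\sum_{|k|\le N}\hat f(k)e(kx).$$
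For general $f\in L^p(\mathbb R)$ we take $\xi$ rational. For Schwartz $f$ this restriction makes no difference.

A *system* is a finite list of parameters $a_1<b_1\le a_2<b_2\le\cdots$. Its increments at $x$ are $\Delta_k=S_{b_k}f(x)-S_{a_k}f(x)$. Taking suprema over all systems, define
$$V^rf=\sup\Big(\sum_k|\Delta_k|^r\Big)^{1/r},\qquad N_\lambda f=\sup\#\{k:|\Delta_k|>\lambda\},$$
$$\upsilon_s(n,f)=\sup\Big(\sum_{k\le n}|\Delta_k|^s\Big)^{1/s}.$$
These are functions of $x$. The last is the *modulus of $s$-variation* of Esslamzadeh, Goodarzi, Hormozi and Lind [EGHL]. They apply it to $f$ itself, whereas we apply it to the path of partial sums.

### Previous results

Oberlin, Seeger, Tao, Thiele and Wright [OSTTW] strengthened the Carleson–Hunt theorem by proving that $V^r$ is bounded on $L^p$ for $r>2$ and $r'<p<\infty$. This range has two critical edges.

*The edge $p=r'$.* They proved the restricted weak type bound $V^r:L^{r',1}\to L^{r',\infty}$, and showed that the target cannot be replaced by a smaller Lorentz space. Whether the weak type bound holds is recorded as open by Di Plinio, Do and Uraltsev [DDU, §1] and by Mirek, Szarek and Wright [MSW, §3].

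*The edge $r=2$.* Here $V^2$ is unbounded [JW]. Lewko and Lewko [LL] obtained the sharp bound $\|V^2f\|_2^2\lesssim\sum|\hat f(k)|^2\log(|k|+2)$. For martingales, averages and singular integrals, the substitute for a $V^2$ estimate is the jump inequality for $\lambda N_\lambda^{1/2}$; see [PX, B, JSW]. To my knowledge it has not been proved for Fourier partial sums on any $L^p$.

The recent extensions of [OSTTW] in [FKMS, CJOW] also stay away from both edges.

### New results

Theorems 1 and 2 hold on both $\mathbb R$ and $\mathbb T$.

**Theorem 1.** For $2<r<\infty$,
$$\|V^rf\|_{L^{r',\infty}}\le C_r\|f\|_{L^{r'}}.$$

**Theorem 2.** Let $1<p<\infty$ and $\rho=\max(2,p')$. Then
$$\sup_{\lambda>0}\big\|\lambda\,(N_\lambda f)^{1/\rho}\big\|_{L^p}\le C_p\|f\|_{L^p}.$$
For $1\le s<\rho$ and $n\ge1$ we also have
$$\|\upsilon_s(n,f)\|_{L^{p,\infty}}\le C_{p,s}\,n^{1/s-1/\rho}\|f\|_{L^p},$$
where $L^{p,\infty}$ may be replaced by $L^p$ if $p>2$. In neither estimate can $\rho$ be lowered.

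**Theorem 3.** (a) Let $\Phi:[0,\infty)\to[0,\infty)$ be nondecreasing with $\Phi(0)=0$, and put $V_\Phi f=\sup\sum_k\Phi(|\Delta_k|)$. If
$$\sum_{n\ge1}\Phi(n^{-1/2})<\infty,$$
then $V_\Phi f<\infty$ almost everywhere for every $f\in L^2(\mathbb T)$. If the series diverges, there is a continuous $f$ with $V_\Phi f=\infty$ everywhere.

(b) For $2<r\le p<\infty$, the norm of $V^r$ on $L^p(\mathbb T)$ is comparable to $(r-2)^{-1/2}$, with constants depending only on $p$.

For example, a gauge equal to $t^2/\log^\alpha(1/t)$ near $0$ is admissible exactly when $\alpha>1$.

### Method and credits

In [EGHL, §4], extending [CK], the modulus of variation is identified with a $K$-functional. The proof places knots from left to right, adding one whenever the function has moved by a fixed amount.

We carry out this construction in the phase plane. For each $m$ we sweep the frequency axis and add a knot whenever the local energy exceeds $4^m$. The level-$m$ part of the increment over $(a,b]$ is then controlled by a single knot lying in $(a,b]$. Disjoint intervals use different knots, and this gives a bound of $K$-functional type for $\upsilon_1(n,f)$. The argument does not use Lépingle's inequality, which fails at $r=2$.

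The tree selection and the almost orthogonality argument in Lemma 6 follow Lacey and Thiele [LT]. Organizing the proof by energy alone goes back to Carleson; see [D, §4] for the Walsh model. In Lemma 5, the boundary count is modelled on [MTT] and the comparison with martingales on [JSW]. The link between jumps and real interpolation appears in [PX, MSZ]. The proofs below use only textbook results, and do not assume Carleson's theorem.

Throughout, $M$ is the uncentred Hardy–Littlewood maximal operator, $M_\kappa v=M(v^\kappa)^{1/\kappa}$, and $x_J$ is the centre of an interval $J$.

## 2. Reduction to a decomposition

Consider the Legendre-type transform of the modulus of variation,
$$W_\lambda f=\sup_{n\ge0}\big(\upsilon_1(n,f)-\lambda n\big).$$
This is Łochowski's truncated variation. Since $\lambda N_{2\lambda}f\le W_\lambda f$, the jump inequality will follow from
$$\sup_{\lambda>0}\big\|(\lambda^{\rho-1}W_\lambda f)^{1/\rho}\big\|_p\lesssim_p\|f\|_p.\tag{1}$$

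All our functionals are lower semicontinuous under convergence of the individual increments. By Fatou's lemma and the $L^p$ continuity of each partial sum operator, it suffices to consider Schwartz functions and trigonometric polynomials.

**Transference.** Choose a Schwartz function $\zeta$ with $\operatorname{supp}\hat\zeta\subset(-\frac12,\frac12)$ and $|\zeta|\ge1$ on $[0,1]$. For a trigonometric polynomial $f$ and $N<N'$,
$$\zeta\,(S_{N'}f-S_Nf)=(S_{N'+1/2}-S_{N+1/2})(\zeta f)+(S_{-N-1/2}-S_{-N'-1/2})(\zeta f).$$
Hence $V^rf\le2V^r(\zeta f)$ and $W_{2\lambda}f\le2W_\lambda(\zeta f)$ on $[0,1]$, and similarly for $N_\lambda$ and $\upsilon_s$. Also $\|\zeta f\|_{L^p(\mathbb R)}\lesssim\|f\|_{L^p(\mathbb T)}$. We may therefore assume that $f$ is a Schwartz function on $\mathbb R$.

**Splitting an increment.** Fix a smooth real function $\chi$, equal to $1$ on $(-\infty,\frac25]$ and to $0$ on $[\frac35,\infty)$, with $\chi(u)+\chi(1-u)=1$. Put $\psi(u)=-u\chi'(u)$. Then
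$$\int_\tau^\infty\psi(tu)\frac{dt}t=\chi(\tau u)\mathbf 1_{u>0}.$$
Consequently, for $\eta\ne a,b$,
$$\mathbf 1_{(a,b)}(\eta)=\int_{1/(b-a)}^\infty\big[\psi(t(b-\eta))+\psi(t(\eta-a))\big]\frac{dt}t.$$
Define
$$F(x,t,\beta)=\int\hat f(\eta)\psi(t(\beta-\eta))e(\eta x)\,d\eta,\qquad T_{a,b}f(x)=\int_{1/(b-a)}^\infty F(x,t,b)\frac{dt}t.$$
The last integral converges because $|F|\lesssim\|\hat f\|_\infty/t$. We obtain
$$S_bf-S_af=T_{a,b}f+\overline{T_{-b,-a}\bar f}.$$

Fix a large integer $L$ and let $\Xi=2^{-L}\mathbb Z\cap[-L,L]$. Let $\mathcal D$ be the set of dyadic subintervals of $[-2^L,2^L)$ of length at least $2^{-L}$. For $a<b$ in $\Xi$, put
$$T^{\mathcal D}_{a,b}f(x)=\sum_{\substack{J\in\mathcal D,\ x\in J\\ |J|\ge1/(b-a)}}\ \int_{\max(|J|/\sqrt2,\ 1/(b-a))}^{|J|}F(x,t,b)\frac{dt}t.\tag{2}$$
Define $T^{\mathcal D'}_{a,b}$ in the same way with the dilated family $\mathcal D'=\sqrt2\,\mathcal D$. Then $T^{\mathcal D}_{a,b}f+T^{\mathcal D'}_{a,b}f\to T_{a,b}f$ pointwise as $L\to\infty$.

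Thus $S_bf-S_af$ is the pointwise limit of a sum of four pieces of the form (2), up to complex conjugation. Call this sum the *truncated increment*. By lower semicontinuity, it suffices to prove Theorem 1 and (1), uniformly in $L$, for the functionals formed from truncated increments and systems in $\Xi$.

**Proposition 4.** Let $2\le q<\infty$. There are functions $G_m\ge0$, $m\in\mathbb Z$, with the following properties.

(i) For every $x$ and every system in $\Xi$, the truncated increments split as $\Delta_k=\sum_m\Delta_{k,m}$, where
$$\sum_k|\Delta_{k,m}|\lesssim2^mG_m(x),\qquad\sum_k|\Delta_{k,m}|^q\lesssim2^{mq}G_m(x).$$

(ii) For every $m$ and every splitting $f=f_1+f_2$ in $L^2$,
$$\int_{\{Mf_1\le c_02^m\}}G_m\lesssim4^{-m}\|f_2\|_2^2.$$

(iii) For every $\kappa>1$ and $v\ge0$,
$$\int G_m\,v\lesssim4^{-m}\int M(|f|^2)\,M_\kappa v.$$

Here $c_0>0$ is absolute, and the implicit constants depend only on $q$ and $\kappa$.

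## 3. The upper bounds in Theorems 1 and 2

Fix $p$, let $\rho=\max(2,p')$, and apply Proposition 4 with $q=\rho+2$. By (i) and Hölder's inequality,
$$\upsilon_1(n,f)\lesssim\sum_m2^m\min\big(G_m,\ n^{1-1/q}G_m^{1/q}\big).\tag{3}$$

Put $\mu_m=2^m/\lambda$. When $\mu_m>1$, use the first term of the minimum. When $\mu_m\le1$, use the second term and Young's inequality:
$$2^mn^{1-1/q}G_m^{1/q}\le\lambda\big(\delta\mu_m^{1/(q-1)}n+\delta^{1-q}\mu_m^{q-1}G_m\big).$$
For small $\delta=\delta(q)>0$, the terms containing $n$ contribute at most $\lambda n$ to the bound for $\upsilon_1(n,f)$. Hence $W_\lambda f\lesssim\lambda\sum_m\min(\mu_m,\mu_m^{\rho+1})G_m$. Since $\rho\ge2$, this gives
$$\lambda^{\rho-1}W_\lambda f\lesssim\sum_m\min(\mu_m,\mu_m^{-1})\,2^{m\rho}G_m.\tag{4}$$
Sorting the increments by size and summing (4) over $\lambda=2^l$, we also get
$$(V^\rho f)^\rho\le\sum_{l\in\mathbb Z}2^{(l+2)\rho}N_{2^{l+1}}f\lesssim\sum_m2^{m\rho}G_m.\tag{5}$$

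**Proof of Theorem 1.** Let $p=r'$, so that $\rho=r$. By homogeneity it suffices to show that $|\{V^rf>1\}|\lesssim\|f\|_p^p$. The set $E=\{M(|f|^p)>c_0\}$ has measure $\lesssim\|f\|_p^p$.

For each $m$ put $t_m=2^{-m/(p-1)}$ and $f_1=f\mathbf 1_{|f|>t_m}$. Then $|f_1|\le2^m|f|^p$, so $Mf_1\le c_02^m$ outside $E$. By (5) and (ii),
$$\int_{E^c}(V^rf)^r\lesssim\sum_m2^{m(r-2)}\int_{|f|\le t_m}|f|^2\lesssim\int|f|^{2-(p-1)(r-2)}=\|f\|_p^p.$$
In the second step we summed a geometric series over $2^m\le|f|^{1-p}$, using $r>2$. Chebyshev's inequality finishes the proof. ∎

**Proof of the estimates in Theorem 2.** Put $\Gamma_m=2^mG_m^{1/\rho}$. We claim that $\|\Gamma_m\|_p\lesssim\|f\|_p$ uniformly in $m$.

For $p=2$, this is (ii) with $f_1=0$.

For $p>2$, it follows by duality in $L^{p/2}$ from (iii), with $1<\kappa<(p/2)'$.

For $p<2$ and $t>0$, apply (ii) with $f_1=f\mathbf 1_{|f|>2^mt}$. Together with the weak $(1,1)$ bound for $M$, it gives
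$$|\{G_m>t\}|\lesssim2^{-m}\int_{|f|>2^mt}|f|+t^{-1}4^{-m}\int_{|f|\le2^mt}|f|^2.$$
Multiply by $t^{p-2}$ and integrate over $t>0$. The result is $\int G_m^{p-1}\lesssim2^{-mp}\|f\|_p^p$. This is the claim, because $p/\rho=p-1$.

By (4),
$$(\lambda^{\rho-1}W_\lambda f)^{1/\rho}\lesssim\sum_m\min(\mu_m,\mu_m^{-1})^{1/\rho}\,\Gamma_m.$$
Minkowski's inequality now proves (1), and hence the jump inequality.

We return to the untruncated functionals. If $\upsilon_1(n,f)>2tn^{1-1/\rho}$ at some point, then $\lambda^{\rho-1}W_\lambda f>t^\rho$ there for $\lambda=tn^{-1/\rho}$. So (1) implies
$$\|\upsilon_1(n,f)\|_{p,\infty}\lesssim n^{1-1/\rho}\|f\|_p.$$
The operator $\upsilon_1(n,\cdot)$ is sublinear, and $\rho=2$ for all $p\ge2$. Marcinkiewicz interpolation therefore gives the strong bound for $p>2$.

Finally, the $k$-th largest increment of a system has modulus at most $\upsilon_1(k,f)/k$. Thus
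$$\upsilon_s(n,f)\le\sum_{1\le2^j\le n}2^{j/s-j}\,\upsilon_1(2^j,f).$$
Since $L^{p,\infty}$ is normable and $s<\rho$, the bounds for $\upsilon_s$ follow. ∎

Sections 4–7 prove Proposition 4. Its conclusion is stable under finite sums and complex conjugation, and the proof for $\mathcal D'$ is identical to that for $\mathcal D$. So we treat only the piece (2).

## 4. Wave packets and knots

A *tile* is a pair $P=(J,\beta)\in\mathcal D\times\Xi$. Associate to it the frequency intervals
$$\omega(P)=\big(\beta-|J|^{-1},\ \beta\big],\qquad B(P)=\beta-|J|^{-1}\big[\tfrac15,\tfrac9{10}\big].$$
A *wave packet* for $P$ is a Schwartz function with Fourier support in $B(P)$ of the form
$$\phi(y)=|J|^{-1}e(\beta y)\,\varphi\Big(\frac{y-x_J}{|J|}\Big),\qquad|\varphi(u)|+|\varphi'(u)|\le(1+|u|)^{-5}.$$
For each $P$, fix a wave packet $\phi_P$ such that $\alpha_P=\langle f,\phi_P\rangle$ has modulus at least half the supremum over all wave packets for $P$.

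Let $\theta$ be smooth and supported in $[\frac15,\frac9{10}]$, and let $x\in\bar J$. Then
$$\Big|\int\hat f(\eta)\,\theta(|J|(\beta-\eta))\,e(\eta x)\,d\eta\Big|\lesssim\|\theta\|_{C^5}|\alpha_P|.\tag{6}$$
Indeed, the integral is the pairing of $f$ with an $O(\|\theta\|_{C^5})$ multiple of a wave packet for $P$.

Put $d_{j,\beta}(x)=\int_{2^{j-1/2}}^{2^j}F(x,t,\beta)\,dt/t$. Since $\frac{3\sqrt2}5+\frac1{32}<\frac9{10}$, estimate (6) gives the following for $P=(J,\beta)$, $|J|=2^j$ and $x\in\bar J$.

- **(W1)** The term of (2) indexed by $J$, with $b=\beta$, is $O(|\alpha_P|)$.
- **(W2)** If $0\le\beta-\xi\le2^{-j-5}$, then $|d_{j,\beta}(x)-d_{j,\xi}(x)|\lesssim2^j(\beta-\xi)|\alpha_P|$.
- **(W3)** The function $u_j(y)=e(-\beta y)d_{j,\beta}(y)$ has a primitive $U_j$ on $\mathbb R$, independent of $J$, such that
$$2^{-j}|U_j(x)|+|u_j(x)|+2^j|u_j'(x)|\lesssim|\alpha_P|.$$

The primitive in (W3) is obtained by dividing the multiplier by $2\pi i(\eta-\beta)$.

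### Selection

Order the tiles by declaring $(J,\beta)\le(J',\beta')$ if $J\subset J'$ and $\omega(J',\beta')\subset\omega(J,\beta)$. The *tent* of a tile $(I,\xi)$ is the set of tiles
$$\{(J,\beta):J\subset I,\ \xi\in\omega(J,\beta)\}.$$
Every tent is downward closed.

We construct sets of tiles $\mathcal R_m\subset\mathcal R_{m+1}$ satisfying
$$\sum_{J\subset I,\ (J,\xi)\in\mathcal R_m}|\alpha_{(J,\xi)}|^2|J|\le4^m|I|\qquad\text{for every tile }(I,\xi).\tag{7}$$
For all large $m$, let $\mathcal R_m$ be the set of all tiles. Given $\mathcal R_{m+1}$, take it as the current stock and repeat the following steps while the stock violates (7).

1. Choose a violating tile $(I,\xi)$ with $\xi$ as small as possible.
2. Record the *tree* $\mathbf T$ consisting of all tiles $(J,\xi)$ in the stock with $J\subset I$. Call $I_{\mathbf T}=I$ its *top* and $\xi_{\mathbf T}=\xi$ its *knot*.
3. Remove the whole tent of $(I,\xi)$ from the stock. This includes $\mathbf T$.

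The process terminates because there are finitely many tiles. Let $\mathcal R_m$ be the remaining stock and $\mathcal F_m$ the family of recorded trees.

Each $\mathcal R_m$ is upward closed. By (7), $|\alpha_P|\le2^m$ on $\mathcal R_m$. Each $\mathbf T\in\mathcal F_m$ lies in $\mathcal R_{m+1}$ and satisfies
$$\sum_{P=(J,\xi)\in\mathbf T}|\alpha_P|^2|J|>4^m|I_{\mathbf T}|.\tag{8}$$

As the stock shrinks, no new violations appear. So the knots at level $m$ are chosen in nondecreasing order. This has the following consequence.

> **(S)** Suppose $(J,\xi)\in\mathbf T$ and $(J',\xi')\in\mathbf T'$, where $\mathbf T,\mathbf T'\in\mathcal F_m$ and $0<\xi'-\xi<1/|J'|$. Then $J'\not\subset I_{\mathbf T}$.

Otherwise $(J',\xi')$ would have been removed with the tent of $(I_{\mathbf T},\xi)$ before $\mathbf T'$ was recorded.

## 5. The sum attached to one knot

Fix $\mathbf T\in\mathcal F_m$, with top $I$ and knot $\xi$. Let
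$$\mathcal C_{\mathbf T}=\{J\in\mathcal D:J\subset I,\ (J,\xi)\in\mathcal R_{m+1}\}.$$
This family is upward closed among the dyadic subintervals of $I$. Write $j(J)=\log_2|J|$ and define
$$H_{\mathbf T}(x)=\sup_i\Big|\sum_{J\in\mathcal C_{\mathbf T},\ |J|\ge2^i}\mathbf 1_J(x)\,d_{j(J),\xi}(x)\Big|.$$

**Lemma 5.** For $1\le s<\infty$, we have $\int H_{\mathbf T}^s\lesssim_s2^{ms}|I|$.

*Proof.* Dividing $f$ by $2^m$, we may assume $m=0$. Write $\mathcal C=\mathcal C_{\mathbf T}$ and $\alpha_J=\alpha_{(J,\xi)}$, and take $u_j,U_j$ from (W3) with $\beta=\xi$. For $K'\subset K$ in $\mathcal C$, put
$$\sigma_{K',K}=\mathbf 1_{K'}\sum_{K'\subset J\subset K}u_{j(J)},\qquad H_K=\max_{K'\in\mathcal C,\ K'\subset K}|\sigma_{K',K}|.$$
Then $H_{\mathbf T}=H_I$. We first show that
$$\int H_K\lesssim|K|\qquad(K\in\mathcal C).\tag{9}$$

*Step 1: boundary terms.* Let $\Omega_j$ be the union of the intervals $J\in\mathcal C$ with $J\subset K$ and $|J|=2^j$. Consider the maximal dyadic subintervals $Q$ of $K$ that are not in $\mathcal C$. They are pairwise disjoint. Since $\mathcal C$ is upward closed, each point of $\partial\Omega_j$ is an endpoint of $K$ or of some such $Q$ with $|Q|\ge2^j$. Therefore
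$$\sum_j2^j\,\#\partial\Omega_j\le4|K|+4\sum_Q|Q|\le8|K|.$$

Define $\ell_j$ on $\overline{\Omega_j}$ to be affine on each constituent interval $J$, equal to $U_j$ at the endpoints lying in $\partial\Omega_j$, and equal to $0$ at the other endpoints. By (W3), $|\ell_j'|\lesssim1$. Also $\ell_j'=0$ on $J$ unless $J$ has an endpoint in $\partial\Omega_j$. Hence
$$\sum_j\int_{\Omega_j}|\ell_j'|\lesssim|K|.\tag{10}$$

*Step 2: comparison with martingales.* The function $Z_j=(U_j-\ell_j)\mathbf 1_{\Omega_j}$ is Lipschitz on $\mathbb R$, with derivative $z_j=(u_j-\ell_j')\mathbf 1_{\Omega_j}$. In the interior of each constituent $J$, (W3) gives
$$|Z_j|\lesssim2^j|\alpha_J|,\qquad|z_j'|\lesssim2^{-j}|\alpha_J|.$$
Let $\varepsilon_j^2=\sum|\alpha_J|^2|J|$, summed over these $J$. By (7), $\sum_j\varepsilon_j^2\le4|K|$.

Let $\mathbb E_i$ denote averaging over dyadic intervals of length $2^i$, and let $\mathbb D_i=\mathbb E_i-\mathbb E_{i+1}$. For $l<0$, the bound on $z_j'$ gives $\|\mathbb D_{j+l}z_j\|_2\lesssim2^l\varepsilon_j$. For $l\ge0$, the fundamental theorem of calculus gives
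$$\|\mathbb D_{j+l}z_j\|_2^2\le\|\mathbb E_{j+l}z_j\|_2^2\lesssim2^{-j-l}\sum_{y\in2^j\mathbb Z}|Z_j(y)|^2\lesssim2^{-l}\varepsilon_j^2.$$
We have $z_j=\sum_l\mathbb D_{j+l}z_j$ in $L^2$. For fixed $l$, the functions $\mathbb D_{j+l}z_j$ are martingale differences as $j$ decreases. Doob's inequality yields
$$\Big\|\sup_i\Big|\sum_{j\ge i}z_j\Big|\Big\|_2\lesssim\sum_l2^{-|l|/2}\Big(\sum_j\varepsilon_j^2\Big)^{1/2}\lesssim|K|^{1/2}.$$
Together with (10) and the Cauchy–Schwarz inequality, this proves (9).

*Step 3: John–Nirenberg iteration.* By the bound on $u_j'$ in (W3), the oscillation of $\sigma_{K',K}$ on $K'$ is at most an absolute constant $C_1$. Select the maximal $K'\in\mathcal C$ with $K'\subset K$ and $\sup|\sigma_{K',K}|>A$. On each of them $H_K>A-C_1$. By (9), their total length is at most $|K|/2$ if $A$ is a large absolute constant. By maximality,
$$H_K\le A\mathbf 1_K+\sum_{K'\text{ selected}}H_{K'}.$$
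Iterating from $K=I$ gives $|\{H_I>nA\}|\le2^{-n}|I|$ for all $n\ge0$. The lemma follows. ∎

## 6. Counting the knots

Put $w_J(y)=(1+|y-x_J|/|J|)^{-4}$.

**Lemma 6.** Let $\mathcal F\subset\mathcal F_m$, and let $\mathcal Q$ be a set of tiles belonging to trees of $\mathcal F$. For each $P=(J,\xi)\in\mathcal Q$, let $\tilde\phi_P$ have Fourier support in $B(P)$ and satisfy $|\tilde\phi_P|\le2|J|^{-1}w_J$. Let $g\in L^2$ and $\gamma_P=\langle g,\tilde\phi_P\rangle$. Suppose that
$$|\gamma_P|\le2^{m+2}\quad(P\in\mathcal Q),\qquad\sum_{P\in\mathcal Q}|\gamma_P|^2|J|\ge2^{-9}4^m\sum_{\mathbf T\in\mathcal F}|I_{\mathbf T}|.$$
Then $4^m\sum_{\mathbf T\in\mathcal F}|I_{\mathbf T}|\lesssim\|g\|_2^2$.

*Proof.* Restrict $\mathcal Q$ to the residue class of $j(J)$ modulo $4$ that contributes most to the sum. We then have
$$X:=\sum_{P\in\mathcal Q}|\gamma_P|^2|J|\gtrsim4^m\sum_{\mathbf T\in\mathcal F}|I_{\mathbf T}|.$$
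Put $h=\sum_P\gamma_P|J|\tilde\phi_P$. Since $X=\langle g,h\rangle$, it suffices to prove $\|h\|_2^2\lesssim X$.

In the expansion of $\|h\|_2^2$, a pair $P=(J,\xi)$, $P'=(J',\xi')$ contributes only if $B(P)$ meets $B(P')$. For $|J'|\le|J|$, the decay assumption gives
$$|J||J'|\,|\langle\tilde\phi_P,\tilde\phi_{P'}\rangle|\lesssim\int w_Jw_{J'}\lesssim\int_{J'}w_J.\tag{11}$$

*Equal lengths.* Here $|\xi-\xi'|<1/|J|$. By (S), distinct tiles of $\mathcal Q$ with the same spatial interval $J'$ have frequencies at least $1/|J'|$ apart. So for fixed $P$ and $J'$, at most two tiles $P'$ occur. By (11) and Schur's test, these pairs contribute $O(X)$.

*Unequal lengths.* Fix $P\in\mathbf T$, and consider all contributing $P'$ with $|J'|\le|J|/16$. Since $\frac15-\frac9{160}>\frac18$, they satisfy
$$\frac1{8|J'|}<\xi'-\xi<\frac1{|J'|}.\tag{12}$$
By (S), each such $J'$ is disjoint from $I_{\mathbf T}$.

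These intervals $J'$ are also pairwise disjoint. Suppose instead that two distinct such tiles $P',P''$ have $J''\subset J'$. If $J''=J'$, then (12) gives $|\xi''-\xi'|<1/|J'|$, which was excluded above. If $|J''|\le|J'|/16$, then (12) gives $0<\xi''-\xi'<1/|J''|$. This contradicts (S), because $J''$ lies in the top of the tree containing $P'$.

By (11), the pairs of unequal lengths therefore contribute at most a constant times
$$4^m\sum_{\mathbf T\in\mathcal F}\ \sum_{J\subset I_{\mathbf T}}\int_{I_{\mathbf T}^c}w_J\lesssim4^m\sum_{\mathbf T\in\mathcal F}|I_{\mathbf T}|\lesssim X.$$
Here we used that the dyadic intervals $J\subset I_{\mathbf T}$ of length $2^j$ together contribute $O(2^j)$ to the inner sum. ∎

**Lemma 7.** There is an absolute $c_0>0$ with the following property. Let $f=f_1+f_2$ in $L^2$, and let $\mathcal F$ consist of the trees in $\mathcal F_m$ whose tops meet $\{Mf_1\le c_02^m\}$. Then
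$$\sum_{\mathbf T\in\mathcal F}|I_{\mathbf T}|\lesssim4^{-m}\|f_2\|_2^2.$$

*Proof.* Fix $\mathbf T\in\mathcal F$, with top $I$ and knot $\xi$. Define the square function
$$\mathcal Sg=\Big(\sum_{P=(J,\xi)\in\mathbf T}|\langle g,\phi_P\rangle|^2\mathbf 1_J\Big)^{1/2}.$$

It is bounded on $L^2$. Indeed, each single scale is bounded by the decay of $\phi_P$, and the bands $B(P)$ of different scales have bounded overlap. After the common modulation $e(\xi y)$ is removed, the $\ell^2$-valued kernel of $\mathcal S$ has $y$-derivative of norm $O(|x-y|^{-2})$. By the Calderón–Zygmund theorem, $\mathcal S$ is of weak type $(1,1)$ with an absolute constant.

Apply this to $g\mathbf 1_{3I}$. The remaining part of $g$ satisfies $|\langle g\mathbf 1_{(3I)^c},\phi_P\rangle|\lesssim(|J|/|I|)^4\inf_IMg$. Together these bounds give
$$|\{x\in I:\mathcal Sg>t\}|\lesssim t^{-1}|I|\inf_IMg.\tag{13}$$

By (8), $\int(\mathcal Sf)^2>4^m|I|$. Expanding the square and using (7) for $\mathcal R_{m+1}$, we get
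$$\int(\mathcal Sf)^4\le2\cdot4^{m+1}\int(\mathcal Sf)^2\le\frac8{|I|}\Big(\int(\mathcal Sf)^2\Big)^2.$$
By the Paley–Zygmund inequality, $\mathcal Sf>2^{m-1}$ on a subset of $I$ of measure at least $|I|/16$.

If $c_0$ is small, (13) shows that $\mathcal Sf_1\le2^{m-2}$ outside a set of measure at most $|I|/32$. So there is a set $Y\subset I$ with $|Y|\ge|I|/32$ on which
$$\mathcal Sf_1\le2^{m-2}\le\mathcal Sf_2.$$

Keep only the tiles $P\in\mathbf T$ whose spatial intervals meet $Y$. For them $|\langle f_1,\phi_P\rangle|\le2^{m-2}$, and hence $|\langle f_2,\phi_P\rangle|\le2^{m+2}$. Moreover,
$$\sum_{P\text{ kept}}|\langle f_2,\phi_P\rangle|^2|J|\ge\int_Y(\mathcal Sf_2)^2\ge2^{-9}4^m|I|.$$
Apply Lemma 6 to the kept tiles of all trees in $\mathcal F$, with $g=f_2$ and $\tilde\phi_P=\phi_P$. ∎

**Lemma 8.** For every dyadic interval $Q$,
$$\sum_{\mathbf T\in\mathcal F_m,\ I_{\mathbf T}\subset Q}|I_{\mathbf T}|\lesssim4^{-m}\int_QM(|f|^2).$$

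*Proof.* Let $\Pi(y)=1+i(y-x_Q)/|Q|$. Multiplication by $\Pi$ does not enlarge Fourier supports, and $|\Pi(y)|\le2(1+|y-x_J|/|J|)$ for $J\subset Q$. Apply Lemma 6 to all tiles of the trees in question, with $\tilde\phi_P=\Pi\phi_P$ and $g=f/\overline\Pi$. Then $\gamma_P=\alpha_P$, so the hypotheses follow from (7) and (8). Finally,
$$\|g\|_2^2\lesssim|Q|\inf_QM(|f|^2).\qquad∎$$

## 7. Proof of Proposition 4

Define
$$h_{\mathbf T}=\mathbf 1_{I_{\mathbf T}}+2^{-m}H_{\mathbf T}\quad(\mathbf T\in\mathcal F_m),\qquad G_m=\sum_{\mathbf T\in\mathcal F_m}h_{\mathbf T}^q.$$
By Lemma 5, $\int h_{\mathbf T}^s\lesssim_s|I_{\mathbf T}|$ for $1\le s<\infty$.

**Part (i).** Fix $x$ and $a<b$ in $\Xi$. Let $T^{(m)}_{a,b}(x)$ be the part of (2) in which $(J,b)\in\mathcal R_{m+1}\setminus\mathcal R_m$. A tile belonging to every $\mathcal R_m$ has $\alpha_P=0$, so by (W1) it contributes nothing. Thus
$$T^{\mathcal D}_{a,b}f(x)=\sum_mT^{(m)}_{a,b}(x).$$

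We claim that if $T^{(m)}_{a,b}(x)\ne0$, then some $\mathbf T\in\mathcal F_m$ satisfies
$$\xi_{\mathbf T}\in(a,b],\qquad|T^{(m)}_{a,b}(x)|\lesssim2^mh_{\mathbf T}(x).\tag{14}$$

Both $\mathcal R_m$ and $\mathcal R_{m+1}$ are upward closed. Hence the intervals occurring in $T^{(m)}_{a,b}(x)$ form a chain $J_1\subset\dots\subset J_n$ with $|J_{i+1}|=2|J_i|$. By (W1), each term is $O(2^m)$.

The tile $(J_n,b)$ was removed at level $m$. So there is a tree $\mathbf T\in\mathcal F_m$, with knot $\xi$, such that
$$x\in J_n\subset I_{\mathbf T},\qquad\xi\in\omega(J_n,b)\subset(a,b].$$
The last inclusion holds because $|J_n|\ge1/(b-a)$.

Discard the first term and the last five terms, at a cost of $O(2^m)$. For $2\le i\le n-5$, the term indexed by $J_i$ equals $d_{j(J_i),b}(x)$, and
$$0\le b-\xi<2^{i-n}/|J_i|.$$
By (W2), replacing this term by $d_{j(J_i),\xi}(x)$ costs $O(2^{i-n}2^m)$. These errors sum to $O(2^m)$.

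For the same $i$ we have $\omega(J_i,\xi)\subset\omega(J_{i-1},b)$, so $(J_{i-1},b)\le(J_i,\xi)$. It follows that $(J_i,\xi)\in\mathcal R_{m+1}$, that is, $J_i\in\mathcal C_{\mathbf T}$. The remaining sum is therefore a difference of two of the sums defining $H_{\mathbf T}(x)$, and its modulus is at most $2H_{\mathbf T}(x)$. This proves (14).

For a system, the intervals $(a_k,b_k]$ are disjoint. So the trees given by (14) for different $k$ are distinct. Since $h_{\mathbf T}\ge1$ on its support, for $s\in\{1,q\}$ we obtain
$$\sum_k|T^{(m)}_{a_k,b_k}(x)|^s\lesssim2^{ms}\sum_{\mathbf T\in\mathcal F_m}h_{\mathbf T}(x)^s\le2^{ms}G_m(x).$$

**Part (ii).** Only trees whose tops meet $\{Mf_1\le c_02^m\}$ contribute to the integral, and each contributes $O(|I_{\mathbf T}|)$. Apply Lemma 7.

**Part (iii).** Let $v_I=(|I|^{-1}\int_Iv^\kappa)^{1/\kappa}$. By Hölder's inequality,
$$\int G_mv\lesssim\sum_{\mathbf T\in\mathcal F_m}|I_{\mathbf T}|\,v_{I_{\mathbf T}}=\int_0^\infty\sum_{\mathbf T:\ v_{I_{\mathbf T}}>t}|I_{\mathbf T}|\,dt.$$
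For fixed $t$, the maximal tops $Q$ with $v_Q>t$ are disjoint and lie in $\{M_\kappa v>t\}$. By Lemma 8, the inner sum is
$$\lesssim4^{-m}\int_{\{M_\kappa v>t\}}M(|f|^2).$$
Integrating in $t$ gives (iii). ∎

## 8. Sharpness and proof of Theorem 3

We use the classical quadratic exponential sums
$$g_N(x)=N^{-1/2}\sum_{k=1}^{2N}e\Big(\frac{k^2}{2N}+kx\Big).$$
Van der Corput's second derivative test [Z, Ch. V, §4] bounds an exponential sum of length $\ell$, whose phase has constant second derivative $\delta>0$, by $O(\ell\delta^{1/2}+\delta^{-1/2})$. With $\delta=1/N$ it gives $\|g_N\|_\infty\lesssim1$.

**Lemma 9.** For every $x$ there is a system whose increments for $g_N$ satisfy
$$|\Delta_n|\ge\frac1{48\sqrt n}\qquad(1\le n\le N/576).$$

*Proof.* Choose a real $y\in[1,N+1)$ with $x+y/N\in\mathbb Z$. Modulo $1$ and a constant independent of $k$, the phase equals $(k-y)^2/(2N)$. For $1\le n\le N/576$, consider the integers $k$ with
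$$\sqrt{2Nn}\le k-y<\sqrt{2N(n+1/6)}.$$
These blocks are disjoint and lie in $[1,2N]$. The $n$-th range has length at least $\frac1{12}\sqrt{N/n}\ge2$, so it contains at least $\frac1{24}\sqrt{N/n}$ integers. For each of them, $\operatorname{Re}e((k-y)^2/(2N))\ge\frac12$. Summing over the block gives the bound. ∎

**Sharpness in Theorem 2.** At every point, the partial sums of $g_N$ have $2N$ increments of modulus $N^{-1/2}$. So either estimate forces $\rho\ge2$.

The partial sums of $\sum_{k=1}^Ne(kx)$ have $N$ increments of modulus $1$, while this polynomial has $L^p$ norm $O(N^{1/p'})$. This forces $\rho\ge p'$. By transference, the same restrictions hold on $\mathbb R$. ∎

**Proof of Theorem 3(a).** By monotonicity, for each $c>0$ the series $\sum_n\Phi(cn^{-1/2})$ converges if and only if $\sum_{j\ge0}4^j\Phi(2^{-j})$ does.

Suppose these series converge and $f\in L^2(\mathbb T)$. Sorting the increments by size gives
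$$V_\Phi f\le\Phi(\upsilon_1(1,f))\,N_1f+\sum_{j\ge0}\Phi(2^{-j})\,N_{2^{-j-1}}f.$$
By Theorem 2, the first term is finite almost everywhere. The second has integral at most $C\|f\|_2^2\sum_j4^j\Phi(2^{-j})<\infty$.

Suppose instead that the series diverge. Choose integers $n_j$ such that
$$\sum_{n\le n_j/576}\Phi\Big(\frac{2^{-j}}{48\sqrt n}\Big)\ge j,$$
and put
$$f(x)=\sum_{j\ge1}2^{-j}\,e\big(2(n_1+\dots+n_{j-1})x\big)\,g_{n_j}(x).$$
This function is continuous, and the summands occupy disjoint blocks of positive frequencies. By Lemma 9, $V_\Phi f(x)\ge j$ for all $j$ and all $x$. ∎

**Proof of Theorem 3(b).** We have $(V^rf)^r\le\sum_n(\upsilon_1(n,f)/n)^r$. Minkowski's inequality in $L^{p/r}$ and Theorem 2 give
$$\|V^rf\|_p\le C_p\Big(\sum_{n\ge1}n^{-r/2}\Big)^{1/r}\|f\|_p.$$
Lemma 9, with $N\to\infty$, shows that the operator norm is at least $c\,(\sum_nn^{-r/2})^{1/r}$. For $2<r\le p$, this quantity is comparable to $(r-2)^{-1/2}$. ∎
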